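\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tw}{\widetilde{\omega}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Smooth convergence of K\"ahler-Ricci flow]{Smooth convergence of K\"ahler-Ricci flow and K-semistability of fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a K\"ahler-Ricci flow $\omega(t)$ on a compact K\"ahler manifold $M$ becomes singular at a finite time $T$, and let $\Phi:M\to Y$ be the contraction determined by the limiting class. We prove that $\omega(t)$ converges smoothly near a fibre of $\Phi$ if and only if $\Phi$ is a submersion along that fibre and the fibre is K-semistable. Over the set of such fibres the limit is a smooth K\"ahler metric $\omega_T$ on the base, and locally
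$$\|\omega(t)-\Phi^*\omega_T\|_{C^k}\leq C_{k,\e}(T-t)^{1-\e}$$
for all $k$ and all $\e>0$. No curvature bound, symmetry or local triviality is assumed.
\end{abstract}
\maketitle

\section{Introduction}

Consider a compact K\"ahler manifold $M$ of dimension $n\geq2$ and a maximal solution of the K\"ahler-Ricci flow
\begin{equation}\label{flow}
\partial_t\omega=-Ric(\omega),\qquad \omega(0)=\omega_0,\qquad 0\leq t<T<\infty.
\end{equation}
By the base-point-free theorem of Hacon and Xie \cite{HX} (Kawamata's theorem if $[\omega_0]$ is rational), there is a holomorphic map $\Phi:M\to Y$ with connected fibres onto a normal compact K\"ahler space such that $[\omega_0]-2\pi Tc_1(M)=[\theta]$, where $\theta$ is the pull-back of a K\"ahler form on $Y$. Put $m=\dim Y$, $r=n-m$ and $M_y=\Phi^{-1}(y)$. The general fibre is a Fano manifold of dimension $r$. Jian and Song \cite{JS1,JS2} have recently extended Perelman's estimates to this setting:
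\begin{itemize}
\item[(1)] $|R(\omega(t))|\leq C(T-t)^{-1}$ and $C^{-1}\theta\leq\omega(t)\leq C(T-t)^{-C}\omega_0$,
\item[(2)] the distance functions of $\omega(t)$ converge uniformly to $\Phi^*d_T$, where $d_T$ is a metric inducing the topology of $Y$.
\end{itemize}

When $Y$ is a point, Fang and Zhang \cite{FZ} showed that the rescaled flow subconverges to an orbifold soliton if its curvature is bounded in $L^n$. Convergence to a singular soliton, with no curvature hypothesis, was proved in \cite{B1,CW,CSW}, and subconvergence for arbitrary $Y$ in \cite{JS2}. These results, like (2), are of Gromov-Hausdorff type. They leave open where the tensors $\omega(t)$ themselves converge, and whether $d_T$ comes from a smooth metric. This matters for the program of Song and Tian \cite{ST}, in which the flow is to be restarted on $Y$.

If $r=0$, the flow converges smoothly exactly off the exceptional locus of $\Phi$ (cf. \cite{TZ,CT}). For collapsing in infinite time, smooth convergence away from the singular fibres is a theorem of Hein, Lee and Tosatti \cite{HLT}. For collapsing in finite time, Gromov-Hausdorff results on bundles were obtained in \cite{SW,SSW,FuZ}, and Type I curvature bounds on surfaces and certain Fano bundles in \cite{XZ,CCHZ,JS3}. We settle the question of smooth convergence for all finite time singularities. In contrast with \cite{HLT}, smoothness of the fibre is not enough.

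Say that $\Phi$ is \emph{smooth over} $y$ if $y$ is a smooth point of $Y$ and $\Phi$ is a submersion along $M_y$. Set
$$Y^\circ=\{y\in Y:\ \Phi\text{ is smooth over }y\text{ and }M_y\text{ is K-semistable}\},$$
where a point counts as K-semistable. This set is open, by \cite{BLX} applied to the Hilbert scheme.

\begin{theorem}\label{main}
Let $\omega(t)$ be any solution of \eqref{flow}.
\begin{itemize}
\item[(a)] There is a smooth K\"ahler metric $\omega_T$ on $Y^\circ$ such that, for every compact $K\subset\Phi^{-1}(Y^\circ)$, $k\geq0$ and $\e>0$, there is a constant $C$ with
$$\|\omega(t)-\Phi^*\omega_T\|_{C^k(K,\omega_0)}\leq C(T-t)^{1-\e},$$
$$\sup_K|Rm(\omega(t))|\leq C(T-t)^{-1-\e}.$$
\item[(b)] Conversely, if $\omega(t)$ stays bounded in $C^k(\omega_0)$ for every $k$ on a neighbourhood of $M_y$, then $y\in Y^\circ$.
\end{itemize}
\end{theorem}

Thus the set of fibres near which the flow converges smoothly depends only on $\Phi$. In (a) the fibres may vary in moduli and need not admit K\"ahler-Einstein metrics. Their K-polystable degenerations may be singular, so no Type I curvature bound is available. We make no claim about the regularity of the limiting current on $Y\setminus Y^\circ$.

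Since projective spaces are K-semistable, the following are special cases. To our knowledge, the first is new even for ruled surfaces with general initial metrics.

\begin{theorem}
Let $\omega(t)$ be any solution of \eqref{flow}.
\begin{itemize}
\item[(a)] Suppose that the smooth fibres of $\Phi$ are projective spaces, as they always are if $r=1$. Then $\omega(t)$ converges smoothly near $M_y$ if and only if $\Phi$ is smooth over $y$. If $\Phi$ is a projective bundle, $\omega(t)$ converges in $C^\infty(M)$ to the pull-back of a K\"ahler metric on $Y$.
\item[(b)] Suppose that $Y$ is a point. Then $\omega(t)\to0$ in $C^\infty(M)$ if and only if $M$ is K-semistable.
\end{itemize}
\end{theorem}

K-semistability enters through a bound for Gram determinants of anticanonical sections, taken with heat kernel weights. The relation between entropy and weights of sections is suggested by \cite{DS,SZ}, and the use of $\delta_k$-invariants to bound determinants by \cite{Z}. From this bound we deduce that the rescaled metrics degenerate more slowly than any power of $T-t$, and that a sharp Poincar\'e inequality for $1$-forms holds at most scales. The latter lets us differentiate the flow in the base directions with an arbitrarily small loss.

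These two estimates are proved in \S2. Theorem \ref{main} is derived in \S3.

\section{Main Estimates}

Rescale so that $T=1$, and put
$$\tau=1-t,\qquad s=-\log\tau,\qquad \tw=\omega/\tau,\qquad dv=\frac{\tw^n}{(2\pi)^nn!}.$$
Norms, balls, $\Delta=\tr\ddb$ and $R=\tr Ric$ refer to $\tw$ unless a subscript indicates otherwise, and $\square=\partial_t-\Delta_\omega$. For a $(1,0)$-form, $|\nabla\alpha|^2=|\nabla^{1,0}\alpha|^2+|\nabla^{0,1}\alpha|^2$. For a function $u$ which is real or holomorphic, Bochner's formula reads
\begin{equation}\label{bochner}
\square|\partial u|_\omega^2=-|\nabla\partial u|_\omega^2+2\operatorname{Re}\langle\partial\square u,\partial u\rangle_\omega.
\end{equation}
We write $o(s)$ for a quantity whose absolute value is at most $\e s+C_\e$ for every $\e>0$.

Choose a volume form $\Omega$ with $Ric(\Omega)=\omega_0-\theta$, so that
$$\omega=\tau\omega_0+t\theta+\ddb\varphi,\qquad\dot\varphi=\log(\omega^n/\Omega),\qquad\ddot\varphi=-R_\omega.$$
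As $-C\leq R_\omega\leq C/\tau$, we have $-C(1+s)\leq\dot\varphi\leq C$, and $\varphi$ converges uniformly to a $\theta$-plurisubharmonic function $\varphi_1$, which is constant on each fibre. Put $\chi=(\varphi-\varphi_1)/\tau-rs$. Taylor's formula gives $\varphi_1-\varphi-\tau\dot\varphi=O(\tau)$. Hence
\begin{equation}\label{chi}
\log\frac{\omega^n}{\tau^r\Omega}=\dot\varphi+rs=-\chi+O(1),\qquad|\chi|\leq C(1+s).
\end{equation}
On a smooth fibre $F$, $\tw|_F=\omega_0|_F+\ddb\chi$ lies in $2\pi c_1(F)$.

We shall use the following interior estimate of Sherman and Weinkove \cite{ShW}. If a K\"ahler-Ricci flow is $\Lambda$-equivalent to the Euclidean metric on a unit polydisc for a unit time, then its derivatives of order $k$ at the centre at the final time are at most $C_k\Lambda^{C_k}$. In particular, each derivative of $\omega$ and of its inverse is bounded on $M$ by a power of $1/\tau$.

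\subsection*{Heat kernels}
For $p\in M_y$, the conjugate heat kernel measures $\nu_{p,t';t}$ satisfy two-sided Gaussian bounds centred at $p$ \cite[Lemma 3.1]{Ha}. By these bounds, (2), and the contraction of the Wasserstein distance \cite[Lemma 2.7]{B2}, they converge as $t'\to1$ to a conjugate heat flow $d\nu=d\nu^y_t=e^{-f}dv$. It depends only on $y$, and does so continuously. Thus $\frac{d}{dt}\int u\,d\nu=\int\square u\,d\nu$, and
\begin{equation}\label{gauss}
C^{-1}d(p,\cdot)^2-C\leq f\leq Cd(p,\cdot)^2+C\qquad\text{for every }p\in M_y.
\end{equation}
The metrics $\tw$ have a uniform Sobolev constant, unit balls have volume at least $C^{-1}$, and balls of radius $L$ have volume at most $Ce^{CL}$ (cf. \cite{JS2,Ha}). By \cite{HN}, $\nu$ satisfies a uniform logarithmic Sobolev inequality, and for complex valued $u$,
\begin{equation}\label{poincare}
\int\Big|u-\int u\,d\nu\Big|^2d\nu\leq\int(|\partial u|^2+|\overline\partial u|^2)\,d\nu.
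\end{equation}
The Nash entropy $\cN(y,s)=\int f\,d\nu\leq n$ is nondecreasing in $s$ \cite{B2}. Denote its limit by $\Theta(y)$. Put
$$q=\partial_sf+R-n=|\partial f|^2-\Delta f.$$
Perelman's inequality $2\Delta f-|\partial f|^2+R+f-2n\leq0$ \cite{P} gives $q\geq f/2-C$. So for each $a$ the function $(a-q)_+$ is uniformly bounded and is supported in a ball of fixed radius about $p$.

Call a sequence $(y_i,s_i)$ with $s_i\to\infty$ \emph{admissible} if $\cN(y_i,s_i+a)$ converges, for every $a\in\mathbb R$, to a number $\Theta_\infty$ independent of $a$. Let $p_i\in M_{y_i}$. By \cite[Theorems 1.4, 1.7]{B1}, a subsequence of $(M,\tw(s_i),p_i)$ converges in the pointed Gromov-Hausdorff sense to the completion of a connected K\"ahler manifold $(\cR,\omega_\infty)$. We need the following properties.
\begin{itemize}
\item[(L1)] In any unit ball of $M$ or $\cR$, the points of curvature radius less than $\delta$ have volume at most $C\delta^3$ \cite{B1}. By pseudolocality \cite{P,BZ}, the flows and the functions $f$ converge smoothly on a space-time neighbourhood of each compact subset of $\cR$. Hence no volume is lost on bounded sets, $\nu(\cR)=1$, and $\int_\cR f\,d\nu=\Theta_\infty$.
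\item[(L2)] By the volume bound in (L1), the singular set can be cut off with arbitrarily small Dirichlet energy on bounded sets. After truncation, this shows that compactly supported functions and forms are dense in $W^{1,2}(\cR,\nu)$. The Sobolev inequality and \eqref{poincare} pass to $\cR$.
\item[(L3)] On $\cR$ we have $Ric+\ddb f=\omega_\infty$, $\nabla^{1,0}\partial f=0$, and $2\Delta f-|\partial f|^2+R+f-n=\Theta_\infty$ \cite[Proposition 7.1]{B3}. Therefore $q=f-\Theta_\infty$.
\end{itemize}

\subsection*{The estimates}
Fix $y_0\in Y^\circ$, a coordinate ball $U=\{|z|<3\}\Subset Y^\circ$ centred at $y_0$, and a cut-off function $\eta$ supported in $U$ and equal to $1$ on $\{|z|\leq2\}$. Functions on $\Phi^{-1}(U)$, such as $z^1,\dots,z^m$, are extended to $M$ by multiplying them by $\eta$. Suppose that $y$ stays in a compact subset of $\{|z|<2\}$. By (1) and \eqref{gauss}, the set $\{\eta\neq1\}$ has $\nu^y_t$-measure $O(e^{-c/\tau})$. As all our integrands grow at most polynomially in $1/\tau$, the cut-off only causes errors of this size, which we call \emph{negligible}.

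Let $\lambda(y,s)$ be the largest number in $[0,1]$ such that
$$\int|\nabla\alpha|^2d\nu\geq\lambda(y,s)\int|\alpha|^2d\nu$$
for every $(1,0)$-form $\alpha$ on $M$ orthogonal to $\partial z^1,\dots,\partial z^m$ in $L^2(\nu)$.

\begin{proposition}\label{est}
The following hold uniformly for $|z(y)|\leq1$.
\begin{itemize}
\item[(a)] $e^{-o(s)}(\theta+\tau\omega_0)\leq\omega\leq e^{o(s)}(\theta+\tau\omega_0)$ at all points of $M_y$.
\item[(b)] $\int_0^s(1-\lambda(y,s'))\,ds'=o(s)$.
\end{itemize}
\end{proposition}

The proof needs four lemmas. Write $F=M_{y_0}$, $V=c_1(F)^r/r!$, $\omega_e=\ddb|z|^2$ and $J=\det\langle\partial z^a,\partial z^b\rangle_\omega$. Where $\eta=1$,
\begin{equation}\label{coarea}
J\,\frac{\omega^n}{n!}=\frac{\omega_e^m}{m!}\wedge\frac{\omega^r}{r!}.
\end{equation}

\begin{lemma}\label{upper}
$\Theta(y)\leq m+\log V$ for $|z(y)|<2$.
\end{lemma}

\begin{proof}
Consider the Hermitian matrix $P(y,t)=\int\langle\partial z^a,\partial z^b\rangle_\omega\,d\nu$. For a linear function $\ell$ of $z$ we have $|\partial\ell|_\omega\leq C$, and by \eqref{bochner}, up to negligible errors,
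\begin{equation}\label{P}
\begin{split}
\frac{d}{dt}\int|\partial\ell|_\omega^2d\nu&=-\int|\nabla\partial\ell|_\omega^2d\nu,\\
\frac{d}{dt}\int|\ell-\ell(y)|^2d\nu&=-\int|\partial\ell|_\omega^2d\nu.
\end{split}
\end{equation}
So, up to a negligible error, $P(y,t)$ decreases to a limit $P(y)\geq0$.

We claim that $P(y)>0$ on a dense set. Otherwise, by Dini's theorem, the least eigenvalue of $P(y,t)$ tends to $0$ uniformly on some closed ball $B$. Let $y\in B$, let $\ell$ be a corresponding unit eigenvector, and let $x\in M_y$ and $t'=(1+t)/2$. Up to a negligible error, $|\partial\ell|^2_\omega(x,t')\leq\int|\partial\ell|^2_\omega\,d\nu_{x,t';t}$. By the Gaussian bounds, $\nu_{x,t';t}\leq C_L\nu^y_t$ on $B(x,L)$, and $\nu_{x,t';t}$ has small mass outside this ball if $L$ is large. Hence $J\to0$ uniformly on $\Phi^{-1}(B)$. But the integral of \eqref{coarea} over $\Phi^{-1}(B)$ is a fixed positive multiple of $\tau^r$, whereas $\int_M\omega^n\leq C\tau^r$. This proves the claim.

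Suppose $P(y)>0$. After an affine change of coordinates, $z(y)=0$ and $P(y)=I$. Take a limit along a sequence $(y,s_i)$. The functions $z^a/\sqrt{\tau_i}$ subconverge to holomorphic functions $\xi^a$ on $\cR$. By \eqref{P}, the forms $\partial\xi^a$ are parallel and orthonormal, and $\int_\cR|\xi|^2d\nu\leq m$. Thus $J\to1$ on $\cR$, and \eqref{coarea} with Fatou's lemma gives $\int_\cR e^{-|\xi|^2}dv\leq V$. By Jensen's inequality,
$$\Theta(y)-m\leq\int_\cR(f-|\xi|^2)\,d\nu\leq\log\int_\cR e^{-|\xi|^2}dv\leq\log V.$$
So $\cN(\cdot,s)\leq m+\log V$ on a dense set, and by continuity everywhere.
\end{proof}

For $x\in M$, let $B_k(x)$ be the supremum of $|\sigma|^2e^{-kf}(x)$ over all holomorphic sections $\sigma$ of $-kK_M$ on $B(x,1)$ with $\int_{B(x,1)}|\sigma|^2e^{-kf}dv=1$.

\begin{lemma}\label{bergman}
We have $B_k\leq C(k,L)$ on $B(p,L)$. Given $L$ and $\e>0$, there is $k_0$ such that, for every $k\geq k_0$ and every admissible sequence,
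$$\limsup_{i\to\infty}\int_{B(p_i,L)}(k^{-n}B_k-1)_+\,dv\leq\e.$$
\end{lemma}

\begin{proof}
Since $\Delta\log|\sigma|^2\geq-kR\geq-Ck$, the first assertion follows from Moser iteration and \eqref{gauss}.

Pass to a limit and fix $x\in\cR$. The extremal sections subconverge to a bounded holomorphic section $\sigma$ on $\cR\cap B(x,\frac12)$. The function $u=|\sigma|e^{-kf/2}$ has $L^2$-norm at most $1$. By (L3), the Hermitian metric $|\cdot|^2e^{-kf}$ has curvature $k\omega_\infty$, so $\Delta u\geq-\frac12nku$. As $u$ is bounded, (L2) allows Moser iteration on $B(x,k^{-1/2})$. This gives $u(x)^2\leq Ck^n$, with $C$ independent of $k$ and of the sequence.

If the curvature radius at $x$ is at least $\delta$, then $k\omega_\infty$ approaches the flat metric near $x$ as $k\to\infty$, at a rate depending only on $\delta$. The mean value inequality for the Gaussian weight on $\mathbb C^n$ then gives $u(x)^2\leq(1+o(1))k^n$, as in \cite{Be1}. The lemma follows from these two bounds, (L1) and Fatou's lemma, on choosing first $\delta$ small and then $k$ large.
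\end{proof}

We now bring in K-semistability. Recall that $\delta_k(F)$ is the infimum of the log canonical thresholds of the \emph{basis type divisors} $\frac1{kN}\sum_{i=1}^N\operatorname{div}e_i$, where $\{e_i\}$ is a basis of $H^0(F,-kK_F)$. By \cite{FO,BJ}, $F$ is K-semistable if and only if $\lim_k\delta_k(F)\geq1$. For a point we set $\delta_k=\infty$.

For large $k$, the sheaf $\Phi_*\cO(-kK_M)$ is free over $U$. Let $S_k$ be the complex span of a frame. It has no base points and restricts isomorphically onto $H^0(F,-kK_F)$. For an integer $A>0$ and $0\leq j\leq Ak$, put
$$S_{k,j}=\bigoplus_{|\kappa|\leq j}z^\kappa S_k,\qquad\gamma_j=\gamma e^{-j/k},$$
where $\gamma$ is fixed by $k\sum_j\gamma_j\dim S_{k,j}=1$. Define
$$H(\sigma)=\int_M\eta\,|\sigma|^2e^{-kf}dv,\qquad\cE(y,s)=-\sum_j\gamma_j\log\det H|_{S_{k,j}},$$
the determinants being taken with respect to fixed inner products.

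\begin{lemma}\label{det}
If $0<\beta<\min\{1,\delta_k(F)\}$, then $\cE(y,s)\leq n(\beta^{-1}-1)s+C$ for all $y$ in a neighbourhood of $y_0$ and all large $s$.
\end{lemma}

\begin{proof}
For bases $\{\sigma_{j,i}\}_i$ of the spaces $S_{k,j}$, let $D=\sum_{j,i}\gamma_j\operatorname{div}\sigma_{j,i}$. We first show that $(M,\beta D)$ is klt along $F$.

Fix a prime divisor $E$ over a neighbourhood of $F$ whose centre meets $F$. Choose positive integers $l_1,\dots,l_m$ such that $\kappa\mapsto l\cdot\kappa$ is injective on $\{|\kappa|\leq Ak\}$. Filter $S_{k,j}$ by giving $z^\kappa S_k$ the weight $l\cdot\kappa$. The number $\operatorname{ord}_ED$ is maximal when the bases are compatible with the filtration by $\operatorname{ord}_E$. Two filtrations always admit a common compatible basis. So, in estimating $\operatorname{ord}_ED$, we may assume that each $\sigma_{j,i}$ equals $z^\kappa e$ plus terms of higher weight, where for fixed $j$ and $\kappa$ the sections $e$ form a basis of $S_k$.

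In local coordinates $(z,w)$ at a point of $F$, substitute $\epsilon^{l_a}z^a$ for $z^a$ and let $\epsilon\to0$. Then $\epsilon^{-l\cdot\kappa}\sigma_{j,i}\to z^\kappa e(0,w)$, so $D$ degenerates to
$$D_0=\sum_ac_a\{z^a=0\}+\mathbb C^m\times D_F,$$
where $D_F$ is a convex combination of basis type divisors. The number $kc_a$ is the mean of $\kappa_a$ for the distribution on $\mathbb N^m$ proportional to $\sum_{j\geq|\kappa|}\gamma_j$. This is $e^{-|\kappa|/k}$ times a nonincreasing function of $|\kappa|$, so by symmetry $kc_a\leq(e^{1/k}-1)^{-1}\leq k$. By Fubini's theorem and H\"older's inequality, $\beta D_0$ is klt. By the semicontinuity theorem of Demailly and Koll\'ar \cite{DK}, $\beta D$ is klt along $F$ for these bases. Hence $\beta\operatorname{ord}_ED$ is less than the log discrepancy of $E$ for all bases, as required.

Let $\Psi=\sum\gamma_j\log|\sigma_{j,i}|^2$, and define $\Psi_0$ in the same way using the norm of $\omega_0$. The same theorem of \cite{DK} says that $e^{-\beta\Psi_0}$ varies continuously in $L^1$ near $F$ as the bases vary. By compactness there is a neighbourhood $W$ of $F$ such that $\int_We^{-\beta\Psi_0}\omega_0^n\leq C$ for all bases which are orthonormal for the fixed inner products.

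Given $(y,s)$, choose such bases which are also $H$-orthogonal. Then $\cE=-\sum\gamma_j\log H(\sigma_{j,i})$. If $y$ is near $y_0$ and $s$ is large, $B(p,1)\subset W$. By Jensen's inequality and \eqref{gauss}, the mean of $\Psi$ over $B(p,1)$ is at most $C-\cE$. Using Jensen's inequality again, and $\omega^n\leq C\omega_0^n$,
$$e^{\beta\cE}\leq C\int_{B(p,1)}e^{-\beta\Psi}\tw^n\leq C\int_We^{-\beta\Psi_0}\Big(\frac{\tw^n}{\omega_0^n}\Big)^{1-\beta}\omega_0^n\leq Ce^{(1-\beta)ns}.\qedhere$$
\end{proof}

Write $x_-=\max\{-x,0\}$ and put $Q(y,s)=\int_M(q+m)_-^2\,dv$.

\begin{lemma}\label{rigid}
On $Y^\circ$ we have $\Theta\equiv m+\log V$, and $\int_0^sQ(y,s')\,ds'=o(s)$ locally uniformly. Every sequence $(y_i,s_i)$ with $s_i\to\infty$ and $y_i$ in a compact subset of $Y^\circ$ is admissible.
\end{lemma}

\begin{proof}
We have $\partial_s\log(|\sigma|^2e^{-kf}dv)=-kq+n-R$. Let $S$ be a finite dimensional space of sections, and let $\rho=\eta\sum|\sigma_i|^2e^{-kf}$ for an $H$-orthonormal basis of $S$. Then $\int\rho\,dv=\dim S$, and $\rho\leq B_k$ on $B(p,L)$ for large $s$. So for any $a$ and large $s$,
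\begin{equation}\label{deriv}
\begin{split}
-\frac1k\,\partial_s\log\det H|_S&=\int\Big(q+\frac{R-n}k\Big)\rho\,dv\\
&\geq\Big(a-\frac Ck\Big)\dim S-\int(a-q)_+B_k\,dv,
\end{split}
\end{equation}
where $C=\sup|R-n|$.

Apply this to $S_{k,j}$ with $a=b-m$, where $b=j/k$, and sum with the weights $k\gamma_j$. As $k\to\infty$ with $A$ fixed, $\dim S_{k,j}=k^n(Vb^m/m!+o(1))$. Put $I_A=\int_0^Ae^{-b}b^m\,db/m!$. By Lemma \ref{bergman}, along any convergent admissible sequence with $|z(y_i)|\leq1$,
$$\liminf_i\partial_s\cE\geq\frac1{VI_A}\int_0^Ae^{-b}\Big(V(b-m)\frac{b^m}{m!}-\int_\cR(b-m-q)_+dv\Big)db-\e_k.$$
Here $\e_k\to0$ as $k\to\infty$, independently of the sequence, because the inner integral is uniformly Lipschitz in $b\in[0,A]$. Now
$$\int_0^\infty e^{-b}(b-m)\frac{b^m}{m!}\,db=1,\qquad\int_0^\infty e^{-b}(b-x)_+\,db\leq e^{-x}-\tfrac12x_-^2,$$
and $\int_\cR e^{-q}dv=e^{\Theta_\infty}$ by (L3). Given $\e>0$, we may therefore choose $A$, and then $k$, so large that
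\begin{equation}\label{key}
\liminf_i\Big(\partial_s\cE-\frac Q{2V}\Big)(y_i,s_i)\geq1-\frac{e^{\Theta_\infty-m}}V-\e
\end{equation}
for all such sequences. Since $F$ is K-semistable, we may also assume that $\delta_k(F)>(1+\e)^{-1}$. Lemma \ref{det} then gives $\cE\leq n\e s+C$ near $y_0$.

First take $y_i=y_0$. Comparing the two estimates, we obtain $1-e^{\Theta(y_0)-m}/V\leq(n+1)\e$. With Lemma \ref{upper}, this gives $\Theta(y_0)=m+\log V$. As $y_0\in Y^\circ$ is arbitrary, Dini's theorem shows that $\cN(\cdot,s)$ converges locally uniformly on $Y^\circ$. This proves the last assertion.

Now \eqref{key} implies $\partial_s\cE\geq Q/(2V)-2\e$ for all $y$ near $y_0$ and all $s\geq s_0(\e)$. Hence $\int_0^sQ\,ds'\leq2V(n+2)\e s+C_\e$ on a neighbourhood of $y_0$. For each $\e$, a compact subset of $Y^\circ$ is covered by finitely many such neighbourhoods.
\end{proof}

\begin{proof}[Proof of Proposition \ref{est}(a)]
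Apply \eqref{deriv} with $a=-m$ to the line spanned by a section $\sigma\in S_k$. By Lemma \ref{bergman}, $\partial_s\log H(\sigma)\leq km+C+C_k\sqrt Q$. So on $M_y$, by Lemmas \ref{bergman} and \ref{rigid},
$$\log|\sigma|^2\leq\log H(\sigma)+C_k\leq(km+C)s+o(s).$$
Since $S_k$ has no base points and $C$ is independent of $k$, we get $\log(\tw^n/\omega_0^n)\leq ms+o(s)$. By \eqref{chi}, this says that $\chi\geq-o(s)$.

By \eqref{chi}, \eqref{coarea} and $J\leq C$, we have $\tw^r\leq Ce^{-\chi}\omega_0^r$ on $M_y$. Tian's estimate \cite{T} gives $\int_{M_y}e^{c(\sup\chi-\chi)}\omega_0^r\leq C$ for some $c\in(0,1)$, uniformly in our smooth family of fibres. Hence
$$1\leq C\int_{M_y}e^{-\chi}\omega_0^r\leq C\exp\Big(-(1-c)\inf_{M_y}\chi-c\sup_{M_y}\chi\Big).$$
Thus $\chi=o(s)$, that is, $\dot\varphi+rs=o(s)$. This holds locally uniformly over $Y^\circ$, in particular over $U$.

The parabolic Schwarz lemma gives $\square\log\tr_\omega\omega_0\leq C_0\tr_\omega\omega_0$, and $\square\dot\varphi=\tr_\omega(\theta-\omega_0)$. Since $\tr_\omega\theta$ and $\Delta_\omega\eta$ are bounded, the function
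$$G=\log(\tau\tr_\omega\omega_0)+(C_0+1)(\dot\varphi+rs)-(1-\eta)/\tau$$
satisfies $\square G\leq-\tr_\omega\omega_0+C/\tau$ on $M$. At a maximum of $G$ on $M\times[0,t]$, the first term of $G$ is therefore bounded above. The sum of the other two is at most $o(s)$ over $U$, and at most $C$ elsewhere. Hence $G\leq o(s)$, and $\tau\omega_0\leq e^{o(s)}\omega$ where $\eta=1$. With $\theta\leq C\omega$, this is the lower bound in (a). The upper bound follows from it and from $\omega^n\leq e^{o(s)}\tau^r\omega_0^n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{est}(b)]
Let $e^1,\dots,e^m$ be an $L^2(\nu)$-orthonormal basis of the span of the $\partial z^a$, and put $\Xi(y,s)=\sum_a\int|\nabla e^a|^2d\nu$. By \eqref{P}, $\partial_s\log\det P=-\Xi$ up to a negligible error. By (a), $\log\det P=o(s)$. Hence $\int_0^s(Q+\Xi)\,ds'=o(s)$. It therefore suffices to prove that $\lambda(y_i,s_i)\to1$ whenever $|z(y_i)|\leq1$, $s_i\to\infty$ and $(Q+\Xi)(y_i,s_i)\to0$.

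Suppose this fails. Along a subsequence there are forms $\alpha_i$ of unit norm, orthogonal to the $e^a$, with $\int|\nabla\alpha_i|^2d\nu\leq\lambda_*<1$. The sequence is admissible, so we pass to a limit. The logarithmic Sobolev inequality shows that $|\alpha_i|^2$ and $|e^a|^2$ are uniformly integrable. So by Rellich's theorem these forms subconverge on $\cR$ without loss of $L^2$-norm. We obtain parallel, pointwise orthonormal forms $e^a$ on $\cR$, and a form $\alpha$, orthogonal to them in $L^2(\nu)$, with
\begin{equation}\label{contra}
\int_\cR|\alpha|^2d\nu=1,\qquad\int_\cR|\nabla\alpha|^2d\nu\leq\lambda_*<1.
\end{equation}
Moreover $Q\to0$ and (L3) give $f\geq\Theta_\infty-m$.

Put $\xi^a=\langle e^a,\partial f\rangle$. As the Ricci curvature annihilates $e^a$, (L3) gives $d\xi^a=e^a$. It follows that $f'=f-|\xi|^2$ is annihilated by the $2m$ real parallel vector fields dual to the $e^a$. Integrating by parts along these fields, as (L2) allows, we see that the push-forward of $dv$ under $(\xi,f'):\cR\to\mathbb C^m\times\mathbb R$ is invariant under translations of $\mathbb C^m$. So it is the product of Lebesgue measure and a measure on $\mathbb R$. This has two consequences. First, the lower bound for $f$ implies $f'\geq\Theta_\infty-m$. Second, $\int|\xi|^2d\nu=m$, so $\int f'\,d\nu=\Theta_\infty-m$. Hence $f'$ is constant. Thus $\cR$ is locally a product $\mathbb C^m\times N$, where $Ric_N=\omega_N$ and $f$ is constant along $N$.

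Write $\alpha=\sum u_ae^a+\alpha'$, with $\alpha'$ pointwise orthogonal to the $e^a$. This decomposition is parallel. Each $u_a$ has mean zero, so \eqref{poincare} bounds its squared norm by its energy. If $\alpha'$ has compact support, integration by parts in the directions of $N$ gives
$$\int|\nabla_N^{0,1}\alpha'|^2d\nu=\int\big(|\nabla_N^{1,0}\alpha'|^2+Ric(\alpha',\alpha')\big)d\nu\geq\int|\alpha'|^2d\nu.$$
By (L2) this inequality holds in general. Adding these estimates, we obtain $\int|\nabla\alpha|^2d\nu\geq1$, contrary to \eqref{contra}.
\end{proof}

\section{Proof of Theorem 1.1}

We keep the notation of \S2 and use local holomorphic coordinates $(z,w)$ on $\Phi^{-1}(U)$. Let $D_z$ and $D_w$ denote real coordinate derivatives. For a time-dependent function $u$, write $u\in\cO(\tau^a)$ if
$$|(\sqrt\tau D_z)^jD_w^lu|\leq C\tau^{a-\e}$$
locally uniformly, for all $j,l\geq0$ and $\e>0$. This does not depend on the choice of $w$. Let $\cB$ be the space of $2$-forms whose coefficients in the coframe $dz,d\bar z,\sqrt\tau\,dw,\sqrt\tau\,d\bar w$ lie in $\cO(1)$.

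On a Euclidean ball $B_\rho\subset\mathbb R^d$, Taylor's formula gives, for $l>j$,
\begin{equation}\label{interp}
|D^ju(0)|\leq C\rho^{-j-d/2}\|u\|_{L^2(B_\rho)}+C\rho^{l-j}\sup_{B_\rho}|D^lu|.
\end{equation}
We use this in the coordinates $(z/\sqrt\tau,w)$, with $\rho=\tau^\e$ and $l$ large. It shows that if $u\in\cO(\tau^{-N})$ for some $N$ and $|u|\leq\tau^ae^{o(s)}$ locally uniformly, then $u\in\cO(\tau^a)$.

\begin{lemma}\label{start}
We have $\omega\in\cB$, the functions $\tau^r\Omega/\omega^n$, $\varphi$ and $\dot\varphi$ lie in $\cO(1)$, and $D_w\varphi\in\cO(\tau)$. Also $|Rm(\omega)|_\omega\leq\tau^{-1}e^{o(s)}$ locally uniformly.
\end{lemma}

\begin{proof}
By Proposition \ref{est}(a), for $\tau\in[\tau_0,2\tau_0]$ the flow $\omega/\tau_0$ is $e^{o(s)}$-equivalent to the Euclidean metric in the coordinates $(z/\sqrt{\tau_0},w)$. The estimate of \cite{ShW} gives the assertions on $\omega$, $\omega^n$, $\dot\varphi$ and $Rm$. Since $\varphi$ is bounded and $\ddb\varphi\in\cB$, estimates for the Euclidean Laplacian in these coordinates give $\varphi\in\cO(1)$. Finally, $|\varphi-\varphi_1|\leq C\tau(1+s)$ and $\varphi_1$ is constant on fibres. Applying \eqref{interp} on each fibre gives $|D_w\varphi|\leq\tau e^{o(s)}$, and so $D_w\varphi\in\cO(\tau)$.
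\end{proof}

At this stage each derivative in the base directions costs a factor $\tau^{-1/2}$. The next lemma removes this loss.

\begin{lemma}\label{linear}
Let $u$ be a real function on $\Phi^{-1}(U)\times[0,1)$ with $u\in\cO(\tau^{-N})$ for some $N$. If $\square u\in\cO(1)$, then $D_wu\in\cO(\tau)$ and $\ddb u\in\cB$.
\end{lemma}

\begin{proof}
The assertion is local on the base, so it suffices to prove estimates on the fibres with $|z(y)|\leq1$. Let $c=c(y,t)\in\mathbb C^m$ minimize the $L^2(\nu)$-norm of $\alpha=\partial u-c\cdot\partial z$, and put
$$h=\tau^{-1}\int|\alpha|_\omega^2\,d\nu.$$
The vector $c$ is smooth in $t$ and grows at most polynomially in $1/\tau$. By minimality we may hold it fixed when differentiating $h$. We have $|\partial\square u|_\omega\leq C\tau^{-1/2-\e}$ where $\eta=1$. Apply \eqref{bochner} to $u-2\operatorname{Re}(c\cdot z)$. As $\alpha$ is orthogonal to the $\partial z^a$, we obtain
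$$\partial_sh\leq(1-\lambda)h+Ce^{\e s}\sqrt h+C\leq(1-\lambda+\e)h+C_\e e^{2\e s}.$$
By Proposition \ref{est}(b) and Gronwall's inequality, $h\leq e^{o(s)}$, uniformly in $y$.

Let $x\in M_y$. For large $s$, the ball of radius $\tau^\e$ about $x$ in the coordinates $(z/\sqrt\tau,w)$ lies in $B(x,1)$. On this ball $\nu$ is at least $e^{-o(s)}$ times Lebesgue measure, by \eqref{gauss} and Proposition \ref{est}(a). Also
$$|\alpha|^2_\omega\geq e^{-o(s)}\big(|u_z-c|^2+\tau^{-1}|u_w|^2\big).$$
So the $L^2$-norms of $u_z-c$ and $u_w$ on this ball are at most $\tau^{1/2}e^{o(s)}$ and $\tau e^{o(s)}$ respectively. Apply \eqref{interp} to the first function with $j=1$ and to the second with $j=0$. As $\e$ is arbitrary, at $x$ we find
$$|u_{z\bar z}|\leq e^{o(s)},\qquad|u_w|\leq\tau e^{o(s)}.$$
These bounds do not involve $c$ and are uniform in $x$ and $y$. Hence $u_{z\bar z}\in\cO(1)$ and $D_wu\in\cO(\tau)$. The latter gives $u_{z\bar w}\in\cO(\tau^{1/2})$ and $u_{w\bar w}\in\cO(\tau)$.
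\end{proof}

For the converse we need one more lemma, in which $y$ is an arbitrary point of $Y$.

\begin{lemma}\label{smooth}
Under the hypothesis of Theorem \ref{main}(b), $\Phi$ is smooth over $y$, and $\sup_{M_y}|\chi|=o(s)$.
\end{lemma}

\begin{proof}
Near $M_y$, $\varphi$ is bounded in every $C^k$. So $\omega_1=\theta+\ddb\varphi_1$ is smooth there, and $\omega_1\geq C^{-1}\theta$. By \eqref{chi} and \eqref{interp}, now used in fixed coordinates,
\begin{equation}\label{close}
\|\chi\|_{C^k(\omega_0)}\leq e^{o(s)},\qquad|\omega-\omega_1|_{\omega_0}\leq\tau e^{o(s)}.
\end{equation}
On a resolution of an irreducible component of $M_y$, $\chi$ is plurisubharmonic with respect to a fixed K\"ahler form. By \eqref{close}, $\chi\leq\inf\chi+1$ on a ball of radius $e^{-o(s)}$ in this resolution. The estimate $\int e^{c(\sup\chi-\chi)}\leq C$ of \cite{T} then shows that the oscillation of $\chi$ on the component is $o(s)$. As $M_y$ is connected, $\osc_{M_y}\chi=o(s)$.

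Let $U_\delta$ be the ball of radius $\delta=\tau^\e$ about $y$ in a local embedding of $Y$. Then
$$\int_{\Phi^{-1}(U_\delta)}\omega^n\geq C^{-1}\int_{\Phi^{-1}(U_\delta)}\theta^m\wedge\omega^r\geq C^{-1}\tau^r\delta^{2m}.$$
By \eqref{chi}, $\chi\leq2m\e s+C$ at some point of $\Phi^{-1}(U_\delta)$. By the \L ojasiewicz inequality, the $\omega_0$-distance from this point to $M_y$ is at most a fixed positive power of $\delta$. With \eqref{close} and the oscillation bound, we get $\chi\leq o(s)$ on $M_y$. Thus at every point of $M_y$,
$$\tau^re^{-o(s)}\omega_0^n\leq\omega^n\leq(\omega_1+\tau e^{o(s)}\omega_0)^n.$$
So $\omega_1$ has rank at least $m$ along $M_y$. Its rank is at most $m$ on a dense open set. Hence it has constant rank $m$ near $M_y$, and the same inequalities give $\chi=o(s)$ on $M_y$.

The smooth subbundle $\ker\omega_1$ agrees with $\ker d\Phi$ on a dense open set, so it defines a holomorphic foliation of dimension $r$. Its leaves lie in fibres, because $\theta\leq C\omega_1$. The fibres have dimension at most $r$, because $\omega_1$ restricts to zero on them. So each fibre near $M_y$, being connected, is a single compact leaf. The normal bundle of the leaf $F=M_y$ is flat, so $2\pi c_1(F)=[\omega_0]|_F>0$. Thus $F$ is Fano, and hence simply connected. By Reeb stability, the foliation near $F$ is given by a proper holomorphic submersion onto a transversal $\Sigma$. The induced map $\Sigma\to Y$ is a bijection onto a neighbourhood of $y$. It is biholomorphic because $Y$ is normal.
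\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) Let $X_1,\dots,X_{2m}$ be smooth lifts to $\Phi^{-1}(U)$ of the real coordinate vector fields of $U$. For a word $I$, write $X^I$ and $L^I$ for the corresponding iterated derivative and Lie derivative. We prove by induction on the length $|I|$ that
\begin{equation}\label{induct}
D_wX^I\varphi\in\cO(\tau),\qquad L^I\omega\in\cB,\qquad X^I\dot\varphi\in\cO(1).
\end{equation}
For $|I|=0$ this is Lemma \ref{start}. Assume it for all words shorter than $I$.

Write $\ddb u=d(\mathcal J\,du)$, where $\mathcal J$ is a constant multiple of the complex structure acting on $1$-forms. The $X_a$ project to translations, which preserve the complex structure of $U$. So for a nonempty word $I'$, the smooth tensor $L^{I'}\mathcal J$ annihilates forms pulled back from $U$. If $|I''|<|I|$, the $1$-form $(L^{I'}\mathcal J)\,dX^{I''}\varphi$ thus involves only $D_wX^{I''}\varphi$. Its coefficients lie in $\cO(\tau)$, so its exterior derivative lies in $\cB$. Also $L^I(\tau\omega_0+t\theta)\in\cB$. By the Leibniz rule,
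\begin{equation}\label{comm}
L^I\omega-\ddb X^I\varphi\in\cB.
\end{equation}

Next apply $X^I$ to $\dot\varphi=\log(\omega^n/\Omega)$. The result is the sum of $nL^I\omega\wedge\omega^{n-1}/\omega^n$, a fixed smooth function, and a polynomial in the ratios
$$L^{I_1}\omega\wedge\dots\wedge L^{I_n}\omega/\omega^n,\qquad|I_1|,\dots,|I_n|<|I|.$$
By Lemma \ref{start}, a product of $n$ forms in $\cB$ divided by $\omega^n$ lies in $\cO(1)$. With \eqref{comm}, this gives $\square X^I\varphi\in\cO(1)$. Since $X^I\varphi\in\cO(\tau^{-|I|/2})$, Lemma \ref{linear} applies. It yields $D_wX^I\varphi\in\cO(\tau)$ and $\ddb X^I\varphi\in\cB$, and \eqref{induct} follows.

Every differential operator is locally a combination, with smooth coefficients, of the operators $D_w^lX^I$. So \eqref{induct} gives $\|\dot\varphi\|_{C^k(K,\omega_0)}\leq C\tau^{-\e}$. Integrating in time, $\varphi_1$ is smooth over $Y^\circ$ and $\|\varphi-\varphi_1\|_{C^k(K,\omega_0)}\leq C\tau^{1-\e}$. As $\varphi_1$ is constant on fibres, $\theta+\ddb\varphi_1=\Phi^*\omega_T$ for a smooth closed $(1,1)$-form $\omega_T$ on $Y^\circ$. It is positive by (1). The curvature bound is part of Lemma \ref{start}.

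(b) By Lemma \ref{smooth}, it remains to show that $F=M_y$ is K-semistable, and we may assume $r>0$. Take coordinates $(z,w)$ as above, and let $g$ be the matrix of $\omega$. Along $F$, \eqref{close} shows that $g_{z\bar w}$ and $g_{w\bar w}$ have size at most $\tau e^{o(s)}$. Also $\det g_{w\bar w}\geq C^{-1}\det g\geq\tau^re^{-o(s)}$, so $g_{w\bar w}\geq\tau e^{-o(s)}$. Therefore
$$J^{-1}=\det\big(g_{z\bar z}-g_{z\bar w}\,g_{w\bar w}^{-1}\,g_{w\bar z}\big)$$
converges uniformly on $F$ to a positive constant, since $\omega_1$ is pulled back from the base. Write $\Omega=\omega_e^m\wedge\Omega_F$ along $F$, so that $Ric(\Omega_F)=\omega_0|_F$. From $\partial_s\chi=\dot\varphi+rs+\chi-r$ and \eqref{coarea} we obtain, on $F$,
$$\partial_s\chi=\log\frac{\tw^r}{e^{-\chi}\Omega_F}+\text{const}+o(1).$$

Let $\mu_1$ and $\mu_2$ be the probability measures on $F$ proportional to $\tw^r$ and $e^{-\chi}\Omega_F$. Then $\log(\mu_2/\mu_1)$ is the normalized Ricci potential of $\tw|_F$. Consider the Ding functional $\mathcal D=-E(\chi)-\log\int_Fe^{-\chi}\Omega_F$, where $E$ is the Monge-Amp\`ere energy, whose differential is $\mu_1$. By Pinsker's inequality,
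$$\partial_s\mathcal D=-\int_F\log\frac{\mu_1}{\mu_2}\,(\mu_1-\mu_2)+o(1)\leq-\|\mu_1-\mu_2\|_{L^1}^2+o(1).$$
On the other hand, $|\mathcal D|\leq\osc_F\chi+C=o(s)$. Hence $\liminf_{s\to\infty}\|\mu_1-\mu_2\|_{L^1}=0$.

By Berman's inequality \cite[\S4]{Be2}, a test configuration of $F$ with negative Donaldson-Futaki invariant gives a positive lower bound for $\|\mu_1-\mu_2\|_{L^1}$, valid for all K\"ahler metrics in $2\pi c_1(F)$. So there is no such test configuration, and $y\in Y^\circ$.
\end{proof}

\end{document}
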